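\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbV}{\mathbb{V}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\mcJ}{\mathcal{J}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mfA}{\mathfrak{A}}
\newcommand{\mfB}{\mathfrak{B}}
\newcommand{\mfP}{\mathfrak{P}}
\newcommand{\mfJ}{\mathfrak{J}}
\newcommand{\mfH}{\mathfrak{H}}
\newcommand{\mfF}{\mathfrak{F}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Ind}{Ind}
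\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Desc}{Desc}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Endoscopic lifting and simple types]{Endoscopic lifting from $\SO_{2n+1}$ to supercuspidal representations of $\GL_{2n}$ in every residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a supercuspidal representation of symplectic type of $\GL_{2n}(F)$, where $F$ is a $p$-adic field.
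From the Bushnell--Kutzko type of $\pi$ we construct a finite-dimensional representation of a compact open subgroup of $\SO_{2n+1}(F)$.
We prove that its compact induction is the supercuspidal representation whose endoscopic lifting is $\pi$.
The depth of $\pi$ is arbitrary, and $p=2$ is allowed.
\end{abstract}

\subjclass[2020]{Primary: 22E50; Secondary: 11F70, 11S37}

\maketitle

\section{Introduction}
Let $F$ be a $p$-adic field.
The dual group of the split group $H=\SO_{2n+1}(F)$ is $\Sp_{2n}(\C)$.
An $L$-parameter of $H$ is therefore also an $L$-parameter of $G=\GL_{2n}(F)$, and the local Langlands correspondences for the two groups attach to each $L$-packet of $H$ a representation of $G$, its \textit{endoscopic lifting} \cite{Art}.
This lifting is characterized by character relations or, for generic representations, by $\gamma$-factors.
Supercuspidal representations, on the other hand, are constructed by compact induction.
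To make the correspondence for $H$ explicit, one has to relate the inducing data on the two sides.

A supercuspidal representation $\pi$ of $G$ is a lifting exactly when its $L$-parameter $\phi$ is symplectic; we then say that $\pi$ is \textit{of symplectic type}.
In this case the $L$-packet of $\phi$ consists of a single representation $\sigma_\pi$, which is generic and supercuspidal.
Oi \cite{Oi} determined the inducing datum of $\sigma_\pi$ when $\pi$ is simple supercuspidal and $p$ is odd.
In this paper we construct an inducing datum of $\sigma_\pi$ for every $\pi$ of symplectic type and every $p$.

We need some notation to state the result.
Write $G=\GL(W)$, and let $\bbG\cong\SO_{4n}(F)$ be the special orthogonal group of $\bbV=W\oplus W^\ast$ with the form $Q(x,y)=y(x)$.
In Section \ref{sec:compact} we attach to the Bushnell--Kutzko type of $\pi$ two compact open subgroups $\mcP_0,\mcP_1$ of $\bbG$, and finite-dimensional representations $\kappa_k^+\subset\kappa_k$ of $\mcP_k$.
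A \textit{flag} is a linearly independent sequence $\bz=(z_1,\ldots,z_n)$ in $\bbV$ with $Q(\sum c_iz_i)=c_n^2$, where each $z_i$ is taken modulo its predecessors.
The stabilizer $R_\bz$ of a flag is an extension of $H$ by a unipotent group $N_\bz$, and it carries a natural character $\psi_\bz$.
Let $K_\bz$ be the image of $R_\bz\cap\mcP_k$ in $H$.
It acts on
\[
D_\bz(\kappa):=(\kappa\otimes\psi_\bz^{-1})^{N_\bz\cap\mcP_k}\qquad(\kappa=\kappa_k\text{ or }\kappa_k^+).
\]
Finally, the \textit{height} of $(k,\bz)$ is an integer which measures the size of the vector $z_1$ (Definition \ref{defn:height}).

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $p$ be any prime, and let $\pi$ be any supercuspidal representation of $\GL_{2n}(F)$ of symplectic type.
\begin{enumerate}
\item Among the pairs $(k,\bz)$ with $k\in\{0,1\}$ and $D_\bz(\kappa_k^+)\neq0$, there is one of least height.
It is unique up to the action of $\mcP_k$ on $\bz$.
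\item For this pair, the representation
\[
\cInd_{K_\bz}^{\SO_{2n+1}(F)}D_\bz(\kappa_k^+)
\]
is irreducible and supercuspidal, and its endoscopic lifting is $\pi$.
\end{enumerate}
\end{thm}

The lifting is identified exactly, and not only up to an unramified twist.
The pair in (1) can be recognized by a computation in finite groups, without comparing it with other pairs (Theorem \ref{thm:main} (3)).
The same construction also detects the wild ramification of the parameter of any generic representation.
Let $t$ be the number of unramified characters which fix $\pi$ under twisting.

\begin{thm}[Theorem \ref{thm:first}]\label{thm:intro2}
Let $\sigma$ be a generic irreducible representation of $H$ with $L$-parameter $\phi_\sigma$.
There is a least height $h(\sigma)$ at which $\Hom_{K_\bz}(D_\bz(\kappa_k),\sigma)$ is nonzero.
At this height the space is one-dimensional, and
\[
t\cdot\bigl(h(\sigma)-h(\sigma_\pi)\bigr)=\Sw(\phi_\sigma\otimes\phi)-\Sw(\phi\otimes\phi).
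\]
In particular $h(\sigma)\geq h(\sigma_\pi)$, with equality if and only if $\phi_\sigma$ and $\phi$ are isomorphic on wild inertia.
\end{thm}

We outline the proof.
The first step is to realize the family of representations of $\bbG$ induced from the unramified twists of $\pi$ as a representation compactly induced from $\mcP_k$.
For odd $p$, such a realization is obtained by intersecting a type of $\GL_{4n}(F)$ with $\bbG$ and applying the Glauberman correspondence \cite{Blo,GKS}.
That correspondence is not available for $p=2$.
We use instead groups of alternating forms which lie between the forms $y-y^\ast$, with $y$ in a given lattice, and all the alternating forms in that lattice.
We show that these groups can be chosen to be exactly self-dual with respect to the simple character of $\pi$.
Every intertwining computation then reduces to one in a general linear group.

The second step is to take the Bessel descent of this family from $\bbG$ to $H$.
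The multiplicity space of a generic $\sigma$ in the descent is a free $\C[X^{\pm1}]$-module of rank one.
By Mackey's formula it is also a direct sum indexed by flags.
The key point is that the height of a flag bounds the degree in $X$, and that a summand of least height is spanned by a monomial.
This monomial is an eigenvector of a Hecke operator.
The Rankin--Selberg functional equation then expresses its degree by the Swan conductor of $\phi_\sigma\otimes\phi$, and shows that its eigenvalue is positive exactly when $\gamma(s,\sigma\times\pi,\psi)$ has a pole at $s=1$.

We comment on earlier work.
For simple supercuspidal representations of $H$, the lifting was found by Adrian \cite{Adr} for large $p$, by Oi \cite{Oi} for odd $p$, and by Adrian--Henniart--Kaplan--Oi \cite{AHKO} for all $p$.
For odd $p$, Tam \cite{Tam} treated epipelagic representations of classical groups, and Blondel--Henniart--Stevens \cite{BHS} treated all supercuspidal representations of symplectic groups up to unramified twists.
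Oi \cite{Oi2} treated toral representations under stronger conditions on $p$.
The recent preprints \cite{Typ,Con} construct inducing data for supercuspidal representations of general reductive groups in all residual characteristics; we do not use them.
What Theorem \ref{thm:intro} adds to such existence results is the relation with the lifting.
For $p=2$ and general $n$, we know of no earlier result in the literature which gives this relation in arbitrary depth.

Several of our tools are borrowed.
The descent is that of Ginzburg--Rallis--Soudry \cite{GRS}.
Combining Mackey's formula with multiplicity one to single out a flag is an idea from \cite{BH,PS}, where it is applied to Whittaker models of $\GL_N$.
The groups of alternating forms are modelled on the form parameters of Bak \cite{Bak}.

We point out two limitations.
First, we do not construct the supercuspidal representations of $H$ whose lifting is not supercuspidal.
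Second, in general the flag in Theorem \ref{thm:intro} is found by a terminating search rather than by a closed formula.
For simple supercuspidal representations we write it down.

The paper is organized as follows.
In Section \ref{sec:types} we collect the properties of simple types that we need.
In Section \ref{sec:form} we construct self-dual form parameters.
In Section \ref{sec:compact} we define $\mcP_k$, $\kappa_k$ and the Hecke operators.
In Section \ref{sec:descent} we study the Bessel descent and the height.
In Section \ref{sec:main} we prove the main theorem and work out the example.
Appendix \ref{sec:Swan} contains an inequality for Swan conductors.

\setcounter{tocdepth}{2}
\tableofcontents

\medbreak
\noindent{\bfseries Notation.}\quad
The field $F$ is a finite extension of $\mathbb{Q}_p$, with ring of integers $\mcO$ and residue field of order $q$.
We fix a nontrivial additive character $\psi$ of $F$.
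Representations are smooth and complex, and supercuspidal representations are irreducible.
The transpose of a linear map $x$ is denoted by $x^\ast$, and $x^{-\ast}:=(x^\ast)^{-1}$.
A map $x\colon Y\to Y^\ast$ is \textit{alternating} if $x^\ast=-x$.

\section{Simple types}\label{sec:types}
\subsection{The lattices attached to a simple type}
Let $\dim W=2n$, and let $\pi$ be a supercuspidal representation of $G=\GL(W)$.
By \cite[(6.2.2), (8.4.1)]{BK} we have $\pi=\cInd_{\bJ}^G\Lambda$ for an extended maximal simple type $(\bJ,\Lambda)$, which is unique up to conjugacy.
It is built from a simple stratum $[\mfA,r,0,\beta]$ and a simple character $\theta$.
We recall the following facts from \cite[Sections 3.1, 3.3, 3.4, 6.2]{BK}.
\begin{itemize}
\item The algebra $E=F[\beta]$ is a field, and $\mfB=\mfA\cap\End_E(W)$ is a maximal order.
If $\varpi$ is a uniformizer of $E$, then $\mfP=\varpi\mfA$ is the radical of $\mfA$, and $|\det\varpi|=q^{-t}$.
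\item There are an order $\mfJ\subset\mfA$ and open ideals $\mfH^1\subset\mfJ^1=\mfJ\cap\mfP$ of $\mfJ$, with $\mfJ=\mfB+\mfJ^1$, $\varpi\in\mfH^1$ and $\mfJ^1\mfJ^1\subset\mfH^1$.
We put $J=\mfJ^\times$, $J^1=1+\mfJ^1$ and $H^1=1+\mfH^1$.
\item The group $\bJ=\varpi^\Z J$ normalizes $\mfJ$, $\mfH^1$ and the character $\theta$ of $H^1$.
The restriction $\Lambda|_J$ is irreducible, and $H^1$ acts on it by $\theta$.
\item The pairing $\theta([g,g'])$ on $J^1/H^1$ is nondegenerate.
\end{itemize}
In depth zero these statements are read with $E=F$, $\mfJ=\mfA$, $\mfH^1=\mfP$ and $\theta=1$.

For $\mu\in\frac12\Z$ we put
\[
\mfF_\mu:=\begin{cases}\varpi^\mu\mfJ&(\mu\in\Z),\\ \varpi^{\mu-1/2}\mfH^1&(\mu\notin\Z).\end{cases}
\]
These lattices decrease with $\mu$, and $\mfF_\mu\subset\mfP^{\lceil\mu\rceil}$.
We say that the elements of $\mfF_\mu$ \textit{have level $\mu$}.
When $xy$ and $yx$ lie in $\mfH^1$, we put
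\[
\{x,y\}:=\theta(1+xy)\,\theta(1+yx)^{-1}.
\]

\begin{lem}\label{lem:symbol}
\begin{enumerate}
\item We have $\mfF_\mu\mfF_\nu\subset\mfF_{\mu+\nu}$.
If $\mu,\nu\notin\Z$, then $\mfF_\mu\mfF_\nu\subset\mfF_{\mu+\nu+1/2}$.
\item If $x\in\mfF_\mu$ and $y\in\mfF_{1/2-\mu}$, then $\{x,y\}=1$.
\item If $x\in\mfJ^1$ and $\{x,y\}=1$ for all $y\in\mfJ^1$, then $x\in\mfH^1$.
\item If $\mu\notin\Z$, $x\in\mfF_{-\mu}$ and $\{x,y\}=1$ for all $y\in\mfF_\mu$, then $x\in\mfF_{1/2-\mu}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (2), we may assume by symmetry that $\mu\in\Z$.
If $x\in\varpi^\mu J$, then $1+xy$ and $1+yx$ are conjugate under $\bJ$.
A general $x$ is a sum of such elements.
With $y'=y(1+xy)^{-1}=(1+yx)^{-1}y$ we have
\[
1+(x+x')y=(1+x'y')(1+xy),\qquad 1+y(x+x')=(1+yx)(1+y'x').
\]
Hence $\{x+x',y\}=\{x,y\}\{x',y'\}$, and (2) follows by induction on the number of summands.

For (3), let $g=1+x$, $z\in\mfJ^1$ and $y=(1+z)^{-1}z$.
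Then $1+gz=(1+xy)(1+z)$ and $1+zg=(1+z)(1+yx)$.
Since $[g,1+zg]=(1+gz)(1+zg)^{-1}$, we get $\theta([g,1+zg])=\{x,y\}=1$.
The elements $1+zg$ exhaust $J^1$, so $g\in H^1$.

For (1) it remains to show that $\mfF_{-1/2}\mfF_{1/2}\subset\mfH^1$, and in (4) we may assume that $\mu=1/2$.
Both statements are trivial in depth zero.
In positive depth we double the stratum, as in \cite{Blo}.
The definitions \cite[(3.1.7), (3.1.8)]{BK} read
\[
\mfH^1=\varpi\mfB+\sum_i\mfP^{\lfloor r_i/2\rfloor+1}\cap\mathcal{B}_i,\qquad
\mfJ^1=\varpi\mfB+\sum_i\mfP^{\lceil r_i/2\rceil}\cap\mathcal{B}_i.
\]
Here the $r_i$ are the jumps of a defining sequence, and the $\mathcal{B}_i$ are the centralizers of the successive approximations to $\beta$, the last one being $\End(W)$.
Consider $\beta$ acting diagonally on $W\oplus W$, with the order $\mfA'=\smat{\mfA}{\mfA}{\mfP}{\mfA}$.
The approximations are the same and the jumps are $2r_i$.
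The formulas above give
\[
\mfH^1(\beta,\mfA')=\mat{\mfH^1}{\mfF_0}{\mfF_1}{\mfH^1},\qquad
\mfJ^1(\beta,\mfA')=\mat{\mfJ^1}{\mfF_{-1/2}}{\mfF_{1/2}}{\mfJ^1}.
\]
(The blocks $\mfF_1$ and $\mfF_{-1/2}$ are obtained from the opposite blocks by conjugation by $\smat01\varpi0$, which normalizes both rings.)
The square of the second ring lies in the first.
This proves (1).

The transfer $\theta'$ of $\theta$ to $\mfA'$ is $\theta\boxtimes\theta$ on the diagonal blocks and is trivial on the two unipotent subgroups \cite[(7.1.19)]{BK}.
Hence $\smat1x01$ pairs trivially with the block upper triangular elements of $J^1(\beta,\mfA')$.
Its commutator with $\smat10y1$ has diagonal component $(1+xy,(1+yx)^{-1})$, so their pairing is $\{x,y\}$.
Now (4) follows from the Iwahori decomposition of $J^1(\beta,\mfA')$ and the nondegeneracy \cite[(3.4.1)]{BK} for $\theta'$.
\end{proof}

The next lemma uses the supercuspidality of $\pi$.

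\begin{lem}\label{lem:key}
Let $x\in\mfJ$.
Suppose that a nonzero vector $v$ of $\Lambda$ satisfies
\[
\Lambda(1+xy)v=\theta(1+yx)v\quad\text{for all $y\in\mfJ$ with $yx\in\mfH^1$}.
\]
Then $x\in J$ or $x\in\mfH^1$.
\end{lem}

\begin{proof}
We may multiply $x$ on either side by elements of $J$.
Since $\mfJ/\mfJ^1=\mfB/\varpi\mfB$ is a matrix algebra, row and column operations reduce us to $x=e+z$, where $e\in\mfB$ is an idempotent, $f=1-e$ and $z\in f\mfJ^1f$.
For $y\in f\mfJ^1f$, the hypothesis says that $\{z,y\}=1$.
By Lemma \ref{lem:symbol} (2) we have $\{z,y\}=\{z,fyf\}$ for every $y\in\mfJ^1$.
Hence $z\in\mfH^1$ by Lemma \ref{lem:symbol} (3).

Now let $y\in e\mfJ f$.
Then $xy=y$, $yx=yz\in\mfH^1$ and $\theta(1+yz)=\theta(1+zy)=1$.
Thus $v$ is fixed by $\bJ\cap U_e$, where $U_e=1+e\End(W)f$.
By Mackey's formula, the Jacquet module of $\pi$ with respect to $U_e$ is nonzero.
Therefore $e=1$ or $e=0$.
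\end{proof}

\subsection{The self-dual case}
From now on $\pi$ is of symplectic type.
Then its central character is trivial, and $g\mapsto\pi(B^{-1}g^{-\ast}B)$ is isomorphic to $\pi$ for every isomorphism $B\colon W\to W^\ast$.
The automorphism $\vartheta_B(g)=B^{-1}g^{-\ast}B$ carries extended maximal simple types to extended maximal simple types.
By their uniqueness, there is a $B_0$ such that $\vartheta_{B_0}$ preserves $\bJ$ and the class of $\Lambda$.
The set of all such $B$ is $B_0\bJ$.
As $\vartheta_{B^\ast}=\vartheta_B^{-1}$ and $\det(B^{-1}B^\ast)=1$, we have $B_0^\ast\in B_0J$.
We do not require $B_0$ to be symmetric or alternating, nor $\vartheta_{B_0}$ to preserve $E^\times$.

The pair $(\bJ,\Lambda)$ determines the other objects.
Indeed, $J$ is the maximal compact subgroup of $\bJ$, and $J^1$ is the maximal normal pro-$p$ subgroup of $J$.
The group $H^1$ consists of the elements of $J^1$ which act by scalars.
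The order $\mfJ$ is additively generated by $J$, and $\mfA$ is the intersection of the maximal orders containing $\mfJ$.
Hence $x\mapsto B_0^{-1}x^\ast B_0$ preserves every $\mfF_\mu$ and every $\mfP^i$.

We use $B_0$ to identify each of the four spaces $\Hom(Y,Y')$, where $Y,Y'\in\{W,W^\ast\}$, with $\End(W)$.
In this way the levels, $\theta$, the symbol $\{\,,\}$ and the valuation $\val(x)=\sup\{i\mid x\in\mfP^i\}$ are defined on all of them.
By the above, transposition preserves levels and valuations, and
\begin{equation}\label{eq:theta}
\theta(g^\ast)=\theta(g)^{-1}\qquad(g\in H^1).
\end{equation}
We also fix an $\mfA$-lattice $L\subset W$.
We put $\val(x)=\sup\{i\mid x\in\varpi^iL\}$ for $x\in W$, and $\val(y)=\val(B_0^{-1}y)$ for $y\in W^\ast$.
For $k\in\Z$ we put $B_k:=B_0\varpi^k$.

\section{Form parameters}\label{sec:form}
\subsection{Definition}
In this section $A$ and $C$ denote alternating maps, one from $W$ to $W^\ast$ and the other from $W^\ast$ to $W$.
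If $a=1+AC$ is invertible, we put $A^C:=a^{-1}A$, and similarly $C^A:=(1+CA)^{-1}C$.
The following identities are immediate:
\begin{gather}
A^C=a^{-1}(A+ACA)a^{-\ast},\label{eq:AC}\\
A^C-A=AC^AA^\ast=-a^{-1}(ACA+ACACA)a^{-\ast},\label{eq:diff}\\
1+A(C+C')=(1+AC)(1+A^CC'),\label{eq:cocycle}\\
1+AC=(1+Ay)(1+yA)^\ast\quad\text{if }C=y-y^\ast-yAy^\ast.\label{eq:transfer}
\end{gather}
We write $A\perp C$ if $AC\in\mfH^1$ and $\theta(1+AC)=1$.
This relation is symmetric by \eqref{eq:theta}.

\begin{defn}
A \textit{form parameter} $\Gamma$ assigns to each $\mu\in\frac12\Z$, and to each of the spaces $\Hom(W,W^\ast)$ and $\Hom(W^\ast,W)$, an additive group $\Gamma_\mu$ of alternating maps of level $\mu$ in that space.
We require the following conditions.
\begin{enumerate}
\item[(F1)] $\Gamma_\mu\subset\Gamma_{\mu-1/2}$, and $y-y^\ast\in\Gamma_\mu$ for all $y$ of level $\mu$.
\item[(F2)] $y\Gamma_\mu y^\ast\subset\Gamma_{\mu+2\nu+\delta}$ for all $y$ of level $\nu$ for which the product is defined.
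Here $\delta=1/2$ if $\mu,\nu\notin\Z$, and $\delta=0$ otherwise.
\item[(F3)] $\Gamma_\mu\perp\Gamma_{1/2-\mu}$, the two groups being taken in opposite spaces.
\end{enumerate}
Let $\Gamma_\mu^\perp$ be the set of alternating $C$ of level $\mu$ with $C\perp\Gamma_{1/2-\mu}$.
We say that $\Gamma$ is \textit{self-dual} if $\Gamma_\mu^\perp=\Gamma_\mu$ for all $\mu$ and in both spaces.
\end{defn}

If $p$ is odd, (F1) forces $\Gamma_\mu$ to consist of all alternating maps of level $\mu$.
If $p=2$, some care is needed, because $\theta(1+AC)$ is not additive in $C$ and $\Gamma_\mu^\perp$ is a priori not a group.

\subsection{Existence of a self-dual form parameter}
\begin{lem}
The groups $\{y-y^\ast\mid y\in\mfF_\mu\}$ constitute a form parameter.
\end{lem}

\begin{proof}
Conditions (F1) and (F2) follow from Lemma \ref{lem:symbol} (1).
Let $C=c-c^\ast$ and $A=b-b^\ast$, with $c$ of level $\mu$ and $b$ of level $1/2-\mu$.
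The map $y\mapsto c+yby^\ast$ preserves $\mfF_\mu$.
It is a contraction for $\val$, since $yb$ and $by^\ast$ lie in $\mfP$.
Its fixed point $y$ satisfies $C=y-y^\ast-yAy^\ast$.
By \eqref{eq:transfer}, \eqref{eq:theta} and Lemma \ref{lem:symbol} (2), we get $\theta(1+AC)=\{A,y\}=1$.
\end{proof}

There are only finitely many form parameters.
Indeed, $\Gamma_\mu$ contains $2C$ for every alternating $C$ of level $\mu$, and $\Gamma_{\mu+2}$ is determined by $\Gamma_\mu$ through (F2).
In particular a maximal one exists.

\begin{prop}\label{prop:selfdual}
A maximal form parameter $\Gamma$ is self-dual.
\end{prop}

\begin{proof}
Clearly $\Gamma_\mu\subset\Gamma_\mu^\perp\subset\Gamma_{\mu-1/2}^\perp$ and $\Gamma_\mu^\perp=-\Gamma_\mu^\perp$.
We first check that the sets $\Gamma_\mu^\perp$ satisfy (F2).
Let $C\in\Gamma_\mu^\perp$, let $y$ have level $\nu$, and let $A\in\Gamma_{1/2-\mu-2\nu-\delta}$.
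Then $y^\ast Ay\in\Gamma_{1/2-\mu}$ by (F2); note that the index of $A$ is not an integer when $\delta=1/2$.
Moreover $AyC$ has level $1/2-\nu$.
By Lemma \ref{lem:symbol} (2),
\[
\theta(1+AyCy^\ast)=\theta(1+y^\ast AyC)=1.
\]
Thus $yCy^\ast\in\Gamma^\perp_{\mu+2\nu+\delta}$.

Suppose that there are pairs $(\mu,C)$ with $C\in\Gamma_\mu^\perp\setminus\Gamma_\mu$.
On these pairs $\val(C)-\mu$ is bounded above, because $C\in\Gamma_\mu$ as soon as $C/2$ has level $\mu$.
Let $d\in\frac12\Z$ be its maximum, and put
\[
\Delta_\mu:=\{C\in\Gamma_\mu^\perp\mid\val(C)-\mu\geq d\}.
\]
Let $\Gamma'_\mu$ be the group generated by $\Gamma_\mu$ and $\Delta_\mu$.
We show that $\Gamma'$ is a form parameter, which contradicts maximality.

By the choice of $d$ we have $\Delta_\mu\subset\Gamma_{\mu-1/2}$.
This gives (F1).
Let $y$ have level $\nu$.
If $\nu\in\Z$, then $y\Delta_\mu y^\ast\subset\Delta_{\mu+2\nu}$.
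If $\nu\notin\Z$, then $\val(y)\geq\nu+1/2$, so the choice of $d$ gives $y\Delta_\mu y^\ast\subset\Gamma_{\mu+2\nu+\delta}$.
This proves (F2).

Valuations are integers, so $\Gamma'_\mu=\Gamma_\mu$ unless $\mu+d\in\Z$.
In proving (F3) we may therefore assume that $\Gamma'_{1/2-\mu}=\Gamma_{1/2-\mu}$.
Let $A$ lie in this group and let $C\in\Gamma'_\mu$.
Then $ACA\in\Gamma'_{1-\mu}\subset\Gamma_{1/2-\mu}$, and hence $A^C\in\Gamma_{1/2-\mu}$ by \eqref{eq:AC}.
By \eqref{eq:cocycle} and induction on the number of summands, every sum of elements of $\Gamma_\mu\cup\Delta_\mu$ is orthogonal to $\Gamma_{1/2-\mu}$.
\end{proof}

We fix a self-dual form parameter $\Gamma$ for the rest of the paper.

\section{Compact subgroups of $\SO_{4n}(F)$}\label{sec:compact}
\subsection{The groups $\mcJ_\mu$ and $\mcP_k$}
Let $\bbG=\SO(\bbV)$, where $\bbV=W\oplus W^\ast$.
For $g\in G$, alternating maps $C\colon W\to W^\ast$ and $A\colon W^\ast\to W$, and an isomorphism $B\colon W\to W^\ast$, we have the elements
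\[
m(g)=\smat g00{g^{-\ast}},\quad u(C)=\smat10C1,\quad\bar u(A)=\smat1A01,\quad w(B)=\smat0{B^{-\ast}}B0
\]
of $\bbG$.
Let $U$ be the group of all $u(C)$, and let $P=m(G)U$ be the stabilizer of $W^\ast$.
If $1+AC$ is invertible, then
\begin{equation}\label{eq:exchange}
\bar u(A)u(C)=u(C^A)\,m(1+AC)\,\bar u(A^C).
\end{equation}
By \eqref{eq:AC} and (F1)--(F3), it follows that
\[
\mcJ_\mu:=u(\Gamma_\mu)\,m(J)\,\bar u(\Gamma_{1/2-\mu})
\]
is a compact open subgroup, and that $\lambda_\mu(u\,m(j)\,\bar u):=\Lambda(j)$ is a representation of it.

The group $m(\bJ)\sqcup w(B_0\bJ)$ contains $m(\bJ)$ with index two and fixes the class of $\Lambda$.
We choose one of the two extensions $\hat\Lambda$ of $\Lambda$ to this group; the choice will be normalized in Corollary \ref{cor:sign}.
For $k\in\Z$ put $w_k:=w(B_k)$.
By (F2), conjugation by $w_k$ exchanges $\mcJ_\mu$ and $\mcJ_{2k+1/2-\mu}$.
We define
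\[
\mcP_k:=\lan\mcJ_k,w_k\ran,\qquad\kappa_k:=\Ind_{\mcJ_k}^{\mcP_k}\lambda_k.
\]
The group $\mcP_k$ preserves the function
\[
\val_k(x,y):=\min\{\val(x),\val(y)-k\}
\]
on $\bbV$, so it is compact.
The subgroup $\mcJ_k$ also preserves $\val_{k-1}$.
Conjugation by $m(\varpi)$ carries $(\mcP_k,\kappa_k)$ to $(\mcP_{k-2},\kappa_{k-2})$.

\subsection{Intertwining}
\begin{lem}\label{lem:intertwine}
Let $A\in\Gamma_{-\mu}$, and suppose that $\bar u(A)$ intertwines $\lambda_\mu$.
Then either $A\in\Gamma_{1/2-\mu}$, or $\mu\in\Z$ and $A\in JB_\mu^{-1}$.
\end{lem}

\begin{proof}
Let $C\in\Gamma_\mu$ with $1+AC\in J$.
Then $C^A\in\Gamma_\mu$ by \eqref{eq:AC} and (F2).
By \eqref{eq:exchange}, the conjugate of $u(C)$ by $\bar u(A)$ is $u(C^A)m(1+AC)\bar u(A^C-A)$.
Hence a nonzero vector $v$ in the image of an intertwining operator satisfies
\begin{equation}\label{eq:fixed}
\Lambda(1+AC)v=v\quad\text{if }C\in\Gamma_\mu,\ 1+AC\in J\text{ and }A^C-A\in\Gamma_{1/2-\mu}.
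\end{equation}

Suppose first that $\mu\notin\Z$.
For every $C\in\Gamma_\mu$ we have $AC\in\mfH^1$ by Lemma \ref{lem:symbol} (1), and $A^C-A=AC^AA^\ast\in\Gamma_{1/2-\mu}$ by (F2).
So $A\perp\Gamma_\mu$.
Taking $C=y-y^\ast-yAy^\ast$, we get $\{A,y\}=1$ for all $y$ of level $\mu$.
By Lemma \ref{lem:symbol} (4), $A$ has level $1/2-\mu$.
Thus $A\in\Gamma_{1/2-\mu}$ by self-duality.

Suppose now that $\mu=k\in\Z$.
We claim that
\begin{equation}\label{eq:claim}
xAx^\ast\in\Gamma_{1/2-k}\quad\text{if $x\in\mfJ$ and $xA$ has level $1/2-k$}.
\end{equation}
Put $A_1=xAx^\ast$, let $C_1\in\Gamma_k$, and put $C=x^\ast C_1x\in\Gamma_k$.
Since $Ax^\ast=-(xA)^\ast$ has level $1/2-k$, we have $AC\in\mfH^1$.
We also have $C^A=x^\ast C_1^{A_1}x$, so
\[
A^C-A=(Ax^\ast)\,C_1^{A_1}\,(Ax^\ast)^\ast\in\Gamma_{1-k}.
\]
By Lemma \ref{lem:symbol} (2) and \eqref{eq:fixed}, $\theta(1+A_1C_1)=\theta(1+AC)=1$.
The claim follows by self-duality.

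Let $y$ have level $k$, with $yA\in\mfH^1$.
Put $x=Ay$ and $C=y-y^\ast-yAy^\ast\in\Gamma_k$.
Then $1+AC\in J$ by \eqref{eq:transfer}, and $xA$ has level $1/2-k$.
By \eqref{eq:claim}, applied first to $x$ and then to $AC$, both
\[
ACA=xA-(xA)^\ast+xAx^\ast\quad\text{and}\quad ACACA=(AC)A(AC)^\ast
\]
lie in $\Gamma_{1/2-k}$.
So does $A^C-A$, by \eqref{eq:diff}.
Now \eqref{eq:fixed} and \eqref{eq:transfer} give $\Lambda(1+Ay)v=\theta(1+yA)v$.
By Lemma \ref{lem:key}, $AB_k$ lies in $J$ or in $\mfH^1$.
In the second case, \eqref{eq:claim} with $x=1$ shows that $A\in\Gamma_{1/2-k}$.
\end{proof}

\subsection{Hecke operators}
We realize all the representations $\Pi_\mu:=\cInd_{\mcJ_\mu}^{\bbG}\lambda_\mu$ inside the space of locally constant compactly supported functions from $\bbG$ to the space of $\Lambda$.
Let $\ell_g$ be the left translation by $g$ on this space, and let
\[
p_\mu f:=\int_{\mcJ_\mu}\lambda_\mu(j)\,\ell_jf\,dj
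\]
be the projector onto $\Pi_\mu$; compact groups have volume one.
On $\Pi_\nu$, the map $p_\mu$ is the average over $u(\Gamma_\mu)$ if $\mu\leq\nu$, and the average over $\bar u(\Gamma_{1/2-\mu})$ if $\mu\geq\nu$.
We have $p_\mu\ell_gp_\mu=0$ unless $g$ intertwines $\lambda_\mu$.

On functions with $f(m(j)g)=\Lambda(j)f(g)$ for $j\in J$, the operator $s_k:=\hat\Lambda(w)\ell_w$ does not depend on $w\in w_km(J)$.
It is an involution, and $s_kp_\mu s_k=p_{2k+1/2-\mu}$.
With the groups $\Gamma$ taken in $\Hom(W^\ast,W)$, we put $d_k:=[\Gamma_{-k}:\Gamma_{1/2-k}]$ and
\begin{equation}\label{eq:alpha}
T_k:=d_k^{1/2}p_ks_k\in\End_{\bbG}(\Pi_k),\qquad
\alpha_k:=\frac{d_k^{1/2}}{\dim\Lambda}\int_{\Gamma_{-k}\cap JB_k^{-1}}\tr\hat\Lambda\bigl(w(A^{-1})\bigr)\,dA.
\end{equation}
Here $\Gamma_{-k}$ has volume one, and the integral is a finite sum.
Since $w(A^{-1})^2=m(-1)$ and $\Lambda(-1)=1$, the number $\alpha_k$ is real.

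\begin{lem}\label{lem:quadratic}
\begin{enumerate}
\item If $\mu\notin\Z$, the maps $p_\mu\colon\Pi_{\mu+1/2}\to\Pi_\mu$ and $p_{\mu+1/2}\colon\Pi_\mu\to\Pi_{\mu+1/2}$ are mutually inverse up to a positive scalar.
\item We have $T_k^2=1+\alpha_kT_k$.
In particular, $p_k\colon\Pi_{k+1/2}\to\Pi_k$ is bijective.
\end{enumerate}
\end{lem}

\begin{proof}
On $\Pi_\mu$ we have $p_\mu p_{\mu+1/2}=\int_{\Gamma_{-\mu}}p_\mu\ell_{\bar u(A)}\,dA$.
If $\mu\notin\Z$, this is a positive scalar by Lemma \ref{lem:intertwine}.
Conjugation by $s_0$ gives the same statement for the opposite composites.
This proves (1).

Let $\mu=k\in\Z$.
Then $T_k^2=d_kp_kp_{k+1/2}$.
The elements $A\in\Gamma_{1/2-k}$ contribute $1$ to it.
For $A\in\Gamma_{-k}\cap JB_k^{-1}$ we have $A^{-1}\in\Gamma_k$ by (F2), and
\[
\bar u(A)=u(A^{-1})\,w(-A^{-1})\,u(A^{-1}).
\]
Thus $p_k\ell_{\bar u(A)}=p_k\hat\Lambda(w(A^{-1}))s_k$ on $\Pi_k$.
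The integral of $\hat\Lambda(w(A^{-1}))$ over these $A$ commutes with $\Lambda(J)$, so it is the scalar $d_k^{-1/2}\alpha_k$.
The remaining $A$ contribute nothing, by Lemma \ref{lem:intertwine}.
\end{proof}

Define $a_k>0$ by $\alpha_k=a_k-a_k^{-1}$.
The eigenvalues of $T_k$ are $a_k$ and $-a_k^{-1}$.
The operator $T_k$ preserves the space $\kappa_k\subset\Pi_k$ of functions supported on $\mcP_k$.

\begin{defn}
We let $\kappa_k^+$ be the eigenspace of $T_k$ in $\kappa_k$ for the positive eigenvalue.
\end{defn}

Let $\Pi:=\cInd_{m(J)U}^{\bbG}\Lambda$ (unnormalized, with $U$ acting trivially), and put $\iota f(g):=\int_Uf(ug)\,du$.

\begin{prop}\label{prop:cover}
The map $\iota\colon\Pi_\mu\to\Pi$ is an isomorphism for every $\mu$.
If we transport $T_0$ and $T_1$ to $\Pi$ by $\iota$, then $X:=T_1T_0$ is a positive multiple of the operator
\[
f\mapsto\bigl(g\mapsto\Lambda(\varpi)^{-1}f(m(\varpi)g)\bigr).
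\]
\end{prop}

\begin{proof}
For $\nu\leq\mu$, the map $p_\nu\colon\Pi_\mu\to\Pi_\nu$ is bijective by Lemma \ref{lem:quadratic}, and $\iota p_\nu=\iota$ on $\Pi_\mu$.
If $\iota f=0$, then $p_\nu f=0$ for $\nu\ll0$, so $f=0$.
Every element of $\Pi$ is of the form $\iota f$ for a compactly supported $m(J)$-equivariant $f$.
For $\nu\ll0$ this $f$ is left invariant under $\bar u(\Gamma_{1/2-\nu})$, and then $\iota f=\iota p_\nu f$.
Hence $\iota$ is bijective.

Let $f\in\Pi_0$, and write $\sim$ for equality up to a positive constant independent of $f$.
As $s_0f\in\Pi_{1/2}$, Lemma \ref{lem:quadratic} (1) gives $T_0\iota f\sim\iota s_0f\sim\iota p_1s_0f$.
Therefore
\[
T_1T_0\iota f\sim\iota s_1p_1s_0f=\iota s_1s_0p_{-1/2}f.
\]
Since $w_1w_0\in m(\varpi^{-1}J)$, the operator $s_1s_0$ is the one in the statement.
It commutes with $\iota$ up to a positive constant, and $\iota p_{-1/2}f=\iota f$.
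\end{proof}

The quadratic relations give $T_1X-X^{-1}T_1=\alpha_0+\alpha_1X$.
It follows that the usual intertwining element
\[
S:=(X^{-1}-X)T_1+\alpha_0+\alpha_1X
\]
satisfies $SX=X^{-1}S$.
If $k\in\{0,1\}$ and a vector $v$ in a module over these operators satisfies $T_kv=\chi v$, then
\begin{equation}\label{eq:S}
Sv=X^{-k}(\chi+\alpha_{1-k}X-\chi^{-1}X^2)\,v.
\end{equation}
To see this, use $\alpha_k=\chi-\chi^{-1}$ and, when $k=0$, $T_1v=\chi^{-1}Xv$.

\section{Bessel descent}\label{sec:descent}
\subsection{Flags}
Let $\bz=(z_1,\ldots,z_n)$ be a flag, as defined in the introduction, and let $Z_i$ be the span of $z_1,\ldots,z_i$.
Thus $z_i$ is given modulo $Z_{i-1}$.
By Witt's theorem $\bbG$ acts transitively on flags.
The stabilizer $R_\bz$ consists of the $r$ with $(r-1)Z_i\subset Z_{i-1}$ for all $i$.
We put
\[
\psi_\bz(r):=\psi(c_1+\cdots+c_{n-1}),\quad\text{where }(r-1)z_{i+1}\in c_iz_i+Z_{i-1}.
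\]
The group $R_\bz$ maps onto the special orthogonal group of the split space $Z_n^\perp/Z_{n-1}$.
We identify the latter group with $H$; this is canonical up to inner automorphisms.
The kernel $N_\bz$ is the unipotent radical of the stabilizer of $Z_1\subset\cdots\subset Z_{n-1}$.

Let $\kappa$ be a finite-dimensional representation of a compact open subgroup $\mcK$ of $\bbG$.
Then
\[
D_\bz(\kappa):=(\kappa\otimes\psi_\bz^{-1})^{N_\bz\cap\mcK}
\]
is a representation of the image $K_\bz$ of $R_\bz\cap\mcK$ in $H$, which is compact and open.
We say that an irreducible representation $\sigma$ of $H$ \textit{occurs} in $D_\bz(\kappa)$ if $\Hom_{K_\bz}(D_\bz(\kappa),\sigma)\neq0$.
If $D_\bz(\kappa)\neq0$ then some $\sigma$ occurs in it, because its compact induction to $H$ is finitely generated.

Choose a basis $e_1,\ldots,e_{2n}$ of $W$, and take as base point the flag
\[
\bz^0:=(e_1,\ldots,e_{n-1},e_n+e_n^\ast).
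\]
We write $R$, $N$ and $\psi_R$ for the objects attached to it.
Then $R=H\ltimes N$, where $H$ acts on the span of $e_n-e_n^\ast$ and the $e_i,e_i^\ast$ with $i>n$.
The functor $\Desc(\mathcal{V}):=(\mathcal{V}\otimes\psi_R^{-1})_N$ from representations of $R$ to representations of $H$ is exact.
Mackey's formula gives
\begin{equation}\label{eq:Mackey}
\Desc\bigl(\cInd_{\mcK}^{\bbG}\kappa\bigr)\cong\bigoplus_{\bz}\cInd_{K_\bz}^HD_\bz(\kappa),
\end{equation}
where $\bz$ runs over the $\mcK$-orbits of flags.
The summand for $\bz=g\bz^0$ comes from the functions supported on $\mcK gR$.

\subsection{The descent of $\Pi$}
Let $I(s)$ be the representation of $\bbG$ obtained by normalized induction from $m(g)u\mapsto|\det g|^{-s}\pi(g)$.
In terms of the action of $P$ on $W^\ast$, it is induced from $\pi|\det|^s$.
We regard the space of $\Lambda$ as a subspace of $\pi$, and for $f\in\Pi$ we put
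\begin{equation}\label{eq:fs}
f_s(g):=\int_G|\det x|^{s+n-1/2}\,\pi(x)^{-1}f(m(x)g)\,dx.
\end{equation}
Since $\pi=\cInd_\bJ^G\Lambda$ and $\bJ=\varpi^\Z J$, Proposition \ref{prop:cover} shows that $f\mapsto f_s$ induces an isomorphism
\begin{equation}\label{eq:special}
\Pi/(X-bq^{ts})\Pi\cong I(s),
\end{equation}
where $b>0$ is independent of $s$.

The spaces $\Pi$ and $I(s)$ consist of the compactly supported sections of equivariant sheaves on $m(J)U\backslash\bbG$ and $P\backslash\bbG$.
In this subsection $z_i$ and $Z_i$ refer to $\bz^0$.
Let $\Omega$ be the open set of those $g\in\bbG$ with $gZ_n\cap W^\ast=0$.
The next two lemmas are standard in the theory of descent (compare \cite[Chapter 5]{GRS}).

\begin{lem}\label{lem:boundary}
For either sheaf, $\Desc$ kills the compactly supported sections over any $R$-stable locally closed subset of the complement of $\Omega$.
\end{lem}

\begin{proof}
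Let $g\notin\Omega$ and $Y=g^{-1}W^\ast$.
The set of $i$ with $z_i\in Z_{i-1}+Y$ is nonempty.
It does not contain $n$, because $Q=1$ on $z_n+Z_{n-1}$.
Let $i$ be its largest element.
Choose $y\in Y\cap(z_i+Z_{i-1})$ and $y'\in(Z_i+Y)^\perp\subset Y$ with $\lan y',z_{i+1}\ran=1$, where $\lan\,,\ran$ is the bilinear form of $Q$.
For $c\in F$, the map
\[
x\mapsto x+c\lan y',x\ran y-c\lan y,x\ran y'
\]
lies in $N\cap g^{-1}Ug$, and $\psi_R$ takes the value $\psi(c)$ on it.
Thus at every point outside $\Omega$ some element of $N$ acts trivially on the stalk, while $\psi_R$ is nontrivial on it.
On each of the finitely many strata defined by the above set of indices, $y$ and $y'$ can locally be chosen continuously.
A compactly supported section on a stratum is therefore killed by averaging against $\psi_R^{-1}$ over a large compact subgroup of $N$.
We conclude by exactness.
\end{proof}

Let $U_G\subset G$ be the upper triangular unipotent subgroup.
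Let $\mathcal{W}$ be a nonzero Whittaker functional on $\pi$ for the character $\psi(\sum x_{i,i+1})$ of $U_G$.

\begin{lem}\label{lem:GG}
There are a maximal unipotent subgroup $U_H$ of $H$ and a generic character $\psi_H$ of it such that $\Desc I(s)\cong\cInd_{U_H}^H\psi_H$.
On sections $f$ supported in $\Omega$, the isomorphism is given by
\begin{equation}\label{eq:inner}
f\mapsto\Bigl(h\mapsto\int_{(N\cap P)\backslash N}\mathcal{W}(f(rh))\,\psi_R(r)^{-1}\,dr\Bigr).
\end{equation}
\end{lem}

\begin{proof}
We have $\Omega=PR$.
Indeed, $N$ moves a maximal isotropic space which meets $Z_n$ trivially to one containing $e_1^\ast,\ldots,e_{n-1}^\ast$, and $H$ is transitive on the spaces of the latter kind in each of the two families.
By Lemma \ref{lem:boundary} we may replace $I(s)$ by the representation compactly induced from $R\cap P=P_H\ltimes(N\cap P)$ to $R$.
Here $P_H$ is the stabilizer in $H$ of $\lan e_{n+1}^\ast,\ldots,e_{2n}^\ast\ran$.

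The image of $N\cap P$ in $G$ is the unipotent radical of type $(1,\ldots,1,n+1)$.
The group $P_H$ maps onto the mirabolic subgroup of $\GL(W/Z_{n-1})$ which fixes $e_n$.
Since $\pi$ is supercuspidal, its twisted Jacquet module for this radical is the compactly induced Gelfand--Graev representation of the mirabolic subgroup \cite[Section 5]{BZ}.
Let $U_H\subset P_H$ be the inverse image of the upper triangular unipotent subgroup, and $\psi_H$ the pullback of the generic character.
The assertion follows by induction in stages.
\end{proof}

For $g\in\bbG$, write $ge_1=(x,y)$ and put $\deg g:=-\val(x)\in\Z\cup\{-\infty\}$.
This function is left $m(J)U$-invariant and right $R$-invariant, and it is finite on $\Omega$.
Let $\Pi[j]$ be the space of $f\in\Pi$ supported in degree $j$.
By Proposition \ref{prop:cover}, $X$ maps $\Pi[j]$ isomorphically onto $\Pi[j+1]$.
By Lemma \ref{lem:boundary},
\[
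\Desc\Pi=\bigoplus_{j\in\Z}\Desc\Pi[j],
\]
and a function supported in degrees $\leq j$, including $-\infty$, has its image in $\bigoplus_{i\leq j}\Desc\Pi[i]$.
By \eqref{eq:special}, $\Desc\Pi[0]\cong\Desc I(s)$.

For an irreducible representation $\sigma$ of $H$, we put
\[
M(\sigma):=(\Desc\Pi\otimes\sigma)_H.
\]
The operators $T_0$ and $T_1$ act on this graded space.
Lemma \ref{lem:GG} and the uniqueness of Whittaker models give the following.

\begin{cor}\label{cor:free}
If $\sigma$ is not generic, then $M(\sigma)=0$.
If $\sigma$ is generic, then $M(\sigma)$ is the free $\C[X^{\pm1}]$-module on a vector $v_\sigma$ of degree zero.
\end{cor}

For generic $\sigma$ we define $c_\sigma\in\C[X^{\pm1}]$ by $Sv_\sigma=c_\sigma(X)v_\sigma$.

\subsection{Heights}
\begin{defn}\label{defn:height}
Let $k\in\Z$, and let $\bz$ be a flag with $z_1=(x,y)$.
The \textit{height} of $(k,\bz)$ is
\[
\hgt(k,\bz):=-2\val_k(z_1)-k=\max\{-2\val(x)-k,\ -2\val(y)+k\}.
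\]
We say that $(k,\bz)$ is \textit{inward} if $\val(x)>\val(y)-k$.
\end{defn}

The height is constant on $\mcP_k$-orbits, and $\hgt(k-2,m(\varpi)\bz)=\hgt(k,\bz)$.
So we may always reduce to $k\in\{0,1\}$, and then the height determines $k$.
If $(k,\bz)$ is inward, then $\hgt(k-1,\bz)=\hgt(k,\bz)-1$.

We apply \eqref{eq:Mackey} to $\Pi\cong\Pi_k=\cInd_{\mcP_k}^{\bbG}\kappa_k$.
For each $k$ we obtain a $T_k$-stable decomposition
\begin{equation}\label{eq:decomp}
M(\sigma)=\bigoplus_{\bz}M_{k,\bz}(\sigma)
\end{equation}
over the $\mcP_k$-orbits of flags.
Every irreducible representation of $H$ is self-dual \cite[Chapter 4]{MVW}.
Hence $M_{k,\bz}(\sigma)$ is dual to $\Hom_{K_\bz}(D_\bz(\kappa_k),\sigma)$, and its eigenspace for the positive eigenvalue of $T_k$ is dual to $\Hom_{K_\bz}(D_\bz(\kappa_k^+),\sigma)$.

\begin{lem}\label{lem:degree}
Let $\sigma$ be generic, and write $\hgt(k,\bz)=2j-k$.
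\begin{enumerate}
\item The space $M_{k,\bz}(\sigma)$ is contained in $X^j\C[X^{-1}]v_\sigma$.
\item If $\sigma$ occurs in $D_{\bz'}(\lambda_k)$ for some $\bz'\in\mcP_k\bz$ with $(k,\bz')$ inward, then $M_{k-1,\bz''}(\sigma)\neq0$ for some $\bz''$ with $\hgt(k-1,\bz'')=\hgt(k,\bz)-1$.
\item If there is no such $\bz'$, then $M_{k,\bz}(\sigma)\subset\C X^jv_\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\bz=g\bz^0$.
If $f\in\Pi_k$ is supported on $\mcP_kgR$, then $\iota f$ is supported on $U\mcP_kgR$.
The degree on this set is at most $-\val_k(z_1)=j$.
This proves (1).

By \eqref{eq:Mackey} for $(\mcJ_k,\lambda_k)$, the space $M_{k,\bz}(\sigma)$ is a direct sum of subspaces $M'_{\bz'}$ indexed by the $\mcJ_k$-orbits in $\mcP_k\bz$.
Here $M'_{\bz'}\neq0$ if and only if $\sigma$ occurs in $D_{\bz'}(\lambda_k)$.
If $\bz'=g'\bz^0$, then $M'_{\bz'}$ comes from the functions $f\in\Pi_k$ supported on $\mcJ_kg'R$.

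Suppose that $(k,\bz')$ is inward.
We have $\iota f=\iota p_{k-1}f$, and $p_{k-1}f$ is supported on $\mcP_{k-1}\mcJ_kg'R$.
So $M'_{\bz'}$ is contained in the sum of the $M_{k-1,\bz''}(\sigma)$ with $\bz''\in\mcJ_k\bz'$.
Since $\mcJ_k$ preserves $\val_{k-1}$, all these pairs have height $\hgt(k,\bz)-1$.
This proves (2).

Suppose that $(k,\bz')$ is not inward, and write $z'_1=(x,y)$.
For $A\in\Gamma_{1/2-k}$ we have $\val(Ay)\geq\val(y)+1-k>\val(x)$.
Hence the degree is constant on $U\mcJ_kg'R$, equal to $-\val(x)=j$.
So $M'_{\bz'}\subset\C X^jv_\sigma$, and (3) follows.
\end{proof}

We write $\ord$ and $\deg$ for the lowest and the highest exponent of a Laurent polynomial.

\begin{prop}\label{prop:first}
Let $\sigma$ be generic, and consider the pairs $(k,\bz)$ with $k\in\{0,1\}$ and $M_{k,\bz}(\sigma)\neq0$.
\begin{enumerate}
\item Their heights have a minimum $h(\sigma)$, and $h(\sigma)=\ord c_\sigma$.
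\item Such a pair has height $h(\sigma)$ if and only if the hypothesis of Lemma \ref{lem:degree} (3) holds.
The pair of height $h(\sigma)$ is unique up to $\mcP_k$, and for it $M_{k,\bz}(\sigma)$ is one-dimensional.
\item Let $\chi(\sigma)$ be the eigenvalue of $T_k$ on this line.
Then $c_\sigma$ has exactly one positive root.
It is $a_0a_1$ if $\chi(\sigma)>0$, and $(a_0a_1)^{-1}$ if $\chi(\sigma)<0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(k,\bz)$ be such a pair, of height $2j-k$.
Take an eigenvector $\xi(X)v_\sigma\in M_{k,\bz}(\sigma)$ of $T_k$, with eigenvalue $\chi$.
From \eqref{eq:S} and $SX=X^{-1}S$ we get
\[
\xi(X^{-1})\,c_\sigma(X)=X^{-k}(\chi+\alpha_{1-k}X-\chi^{-1}X^2)\,\xi(X).
\]
So $c_\sigma\neq0$, and $\ord c_\sigma=\ord\xi+\deg\xi-k\leq2j-k$ by Lemma \ref{lem:degree} (1).
Thus the heights have a minimum.
By Lemma \ref{lem:degree} (2), a pair of least height satisfies the hypothesis of Lemma \ref{lem:degree} (3).
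For any pair satisfying that hypothesis, we have $M_{k,\bz}(\sigma)=\C X^jv_\sigma$ and
\[
c_\sigma(X)=-\chi^{-1}X^{2j-k}(X-\chi a_{1-k})(X+\chi a_{1-k}^{-1}).
\]
In particular its height is $\ord c_\sigma$.
Uniqueness holds because the sum \eqref{eq:decomp} is direct.
As $\chi$ is $a_k$ or $-a_k^{-1}$, the last formula also gives (3).
\end{proof}

\section{Main theorem}\label{sec:main}
\subsection{Gamma factors}
We recall two theorems.
In both, $\gamma(s,\sigma\times\pi,\psi)$ is the Langlands--Shahidi factor.

\begin{thm}[Jiang--Soudry \cite{JS1,JS2}]\label{thm:JS}
There is an injection $\sigma\mapsto\phi_\sigma$ from the generic irreducible representations of $H$ to the $2n$-dimensional symplectic Weil--Deligne representations such that
\[
\gamma(s,\sigma\times\pi',\psi)=\gamma(s,\phi_\sigma\otimes\phi',\psi)
\]
for every supercuspidal representation $\pi'$ of a general linear group, with parameter $\phi'$.
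Every irreducible symplectic representation of the Weil group of dimension $2n$ is $\phi_\sigma$ for a supercuspidal $\sigma$.
\end{thm}

Let $\phi$ be the parameter of $\pi$, and let $\sigma_\pi$ be the representation with $\phi_{\sigma_\pi}=\phi$.
Arthur's lifting preserves the $\gamma$-factors of generic supercuspidal representations (see the appendices of \cite{AHKO}).
So $\sigma_\pi$ is the member of Arthur's $L$-packet for $\phi$, as in the introduction.

\begin{thm}[Soudry \cite{So1,So2}; see also \cite{Kap}]\label{thm:RS}
Let $\sigma$ be generic.
For $\varphi$ in its $\psi_H^{-1}$-Whittaker model and $f\in I(s)$, let $\mathcal{Z}(\varphi,f,s)$ be the integral over $U_H\backslash H$ of the product of $\varphi$ and the function \eqref{eq:inner}.
It converges for $\mathrm{Re}(s)\gg0$ and continues rationally in $q^{-s}$.
There is a meromorphic family of intertwining operators $\mathcal{M}(s)\colon I(s)\to I(-s)$, independent of $\sigma$, such that
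\[
\mathcal{Z}(\varphi,\mathcal{M}(s)f,-s)=\gamma(s+\tfrac12,\sigma\times\pi,\psi)\,\mathcal{Z}(\varphi,f,s).
\]
\end{thm}

Here $\mathcal{M}(s)$ is a scalar multiple of the standard intertwining operator.
Its normalization, which depends on the choice of coordinates, plays no role below.

\begin{prop}\label{prop:gamma}
For generic $\sigma$ and $\sigma'$ we have
\[
\frac{c_\sigma(q^{-ts})}{c_{\sigma'}(q^{-ts})}=\frac{\gamma(s+\frac12,\phi_\sigma\otimes\phi,\psi)}{\gamma(s+\frac12,\phi_{\sigma'}\otimes\phi,\psi)}.
\]
\end{prop}

\begin{proof}
It is enough to treat real $s$ outside a countable set.
By \eqref{eq:special}, $S$ induces a map $I(s)\to I(s')$, where $s'$ is the real number with $bq^{ts'}=(bq^{ts})^{-1}$.
This map is nonzero for all but finitely many $s$, because $c_\sigma\neq0$.
Comparing cuspidal supports, we find $s'=\pm s$ for these $s$.
Hence $b=1$ and $s'=-s$.
Since $I(\pm s)$ is irreducible for general $s$, there is a scalar $e(s)$ such that $(Sf)_{-s}=e(s)\mathcal{M}(s)f_s$ for all $f\in\Pi$.

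Let $f\in\Pi[0]$ be supported in $\Omega$.
We claim that $\mathcal{Z}(\varphi,f_s,s)$ is a constant times $q^{-ds}$, where the integer $d$ does not depend on $\sigma$, $\varphi$ or $f$.
By Mackey's formula and the uniqueness of $\mathcal{W}$, the functional $\mathcal{W}\circ\pi(x)^{-1}$ vanishes on the space of $\Lambda$ unless $x$ lies in a certain double coset $\bJ x_0U_G$.
For $r\in R$, we have $f(m(x)r)=0$ unless $\val(xe_1)=0$.
Since $U_G$ fixes $e_1$, the two conditions together confine $x$ to a single double coset $J\varpi^ix_0U_G$.
On this set $|\det x|$ is constant, so the claim follows from \eqref{eq:fs}.

The form $(f,\varphi)\mapsto\mathcal{Z}(\varphi,f_s,s)$ factors through $M(\sigma)$.
It is nonzero on $v_\sigma$ by Lemma \ref{lem:GG}.
Hence there is a constant $C_\sigma\neq0$ such that, if the class of $f\otimes\varphi$ is $\xi(X)v_\sigma$, then
\[
\mathcal{Z}(\varphi,f_s,s)=C_\sigma\,q^{-ds}\,\xi(q^{ts}).
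\]
The class of $Sf\otimes\varphi$ is $\xi(X^{-1})c_\sigma(X)v_\sigma$.
Theorem \ref{thm:RS} now gives
\[
c_\sigma(q^{-ts})=e(s)\,q^{-2ds}\,\gamma(s+\tfrac12,\sigma\times\pi,\psi).
\]
The first two factors do not depend on $\sigma$, and we conclude by Theorem \ref{thm:JS}.
\end{proof}

\begin{cor}\label{cor:sign}
Exactly one of the two extensions $\hat\Lambda$ satisfies $\alpha_0+\alpha_1>0$.
For this extension and for generic $\sigma$, we have $\chi(\sigma)>0$ if and only if $\sigma\cong\sigma_\pi$.
\end{cor}

\begin{proof}
Let $\sigma\not\cong\sigma_\pi$ be generic; the Steinberg representation is an example.
The semisimplification of $\phi_\sigma$ contains no twist $\phi|\cdot|^z$ with $z$ real.
Otherwise $\phi_\sigma=\phi|\cdot|^z$ by dimension, and then $z=0$ by self-duality.
Hence $\gamma(s+\frac12,\phi_\sigma\otimes\phi,\psi)$ has no real zero or pole.
On the other hand, $\gamma(s+\frac12,\phi\otimes\phi,\psi)$ has a zero at $s=-\frac12$ and a pole at $s=\frac12$.
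By Proposition \ref{prop:gamma}, the positive root of $c_{\sigma_\pi}$ is $q^{t/2}$, and that of $c_\sigma$ is $q^{-t/2}$.

By Proposition \ref{prop:first} (3), $a_0a_1=q^{\pm t/2}$.
The number $\alpha_0+\alpha_1=(a_0+a_1)(1-(a_0a_1)^{-1})$ is therefore nonzero.
It changes sign when $\hat\Lambda$ is replaced by the other extension.
When it is positive we have $a_0a_1=q^{t/2}$, and the last assertion follows from Proposition \ref{prop:first} (3).
\end{proof}

From now on, $\hat\Lambda$ is the extension with $\alpha_0+\alpha_1>0$.
By \eqref{eq:alpha}, this normalization, and hence $\kappa_k^+$, is defined in terms of the type alone.

\subsection{Proof of the main theorem}
\begin{thm}\label{thm:first}
A non-generic representation occurs in no $D_\bz(\kappa_k)$.
A generic representation $\sigma$ occurs at a least height $h(\sigma)$, for a unique orbit of flags and with multiplicity one.
We have
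\[
t\cdot\bigl(h(\sigma)-h(\sigma_\pi)\bigr)=\Sw(\phi_\sigma\otimes\phi)-\Sw(\phi\otimes\phi).
\]
This number is nonnegative, and it is zero if and only if $\phi_\sigma$ and $\phi$ are isomorphic on wild inertia.
\end{thm}

\begin{proof}
The first two assertions are Corollary \ref{cor:free} and Proposition \ref{prop:first}.
Let $\rho$ be a Weil--Deligne representation.
As a rational function of $q^{-s}$, the factor $\gamma(s,\rho,\psi)$ has order $\Sw(\rho)+c(\psi)\dim\rho$ at $0$, where $c(\psi)$ depends only on $\psi$.
Indeed, by multiplicativity we may take $\rho$ irreducible.
Then the $\varepsilon$-factor contributes the Artin conductor and a multiple of $\dim\rho$, and the $L$-factors contribute the dimension of the inertia invariants.
Since $h(\sigma)=\ord c_\sigma$, the formula follows from Proposition \ref{prop:gamma}.
The last assertion is Lemma \ref{lem:Swan}.
\end{proof}

\begin{thm}[Main theorem]\label{thm:main}
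Let $\pi$ be a supercuspidal representation of $\GL_{2n}(F)$ of symplectic type.
Consider the pairs $(k,\bz)$ with $k\in\{0,1\}$ and $D_\bz(\kappa_k^+)\neq0$.
\begin{enumerate}
\item There is such a pair of least height, and it is unique up to the action of $\mcP_k$ on $\bz$.
\item For this pair we have $\sigma_\pi\cong\cInd_{K_\bz}^HD_\bz(\kappa_k^+)$.
\item Such a pair has least height if and only if $D_{\bz'}(\lambda_k)=0$ for every $\bz'\in\mcP_k\bz$ with $(k,\bz')$ inward.
\end{enumerate}
\end{thm}

\begin{proof}
Put $h=h(\sigma_\pi)$.
By Theorem \ref{thm:first}, nothing occurs at a height less than $h$.
Hence $D_\bz(\kappa_k)=0$ at all such heights.

Let $(k,\bz)$ have height $h$, and suppose that $\sigma$ occurs in $D_\bz(\kappa_k^+)$.
Then $\sigma$ is generic and $h(\sigma)=h$.
So $(k,\bz)$ is the pair attached to $\sigma$ in Proposition \ref{prop:first}, and $\chi(\sigma)>0$.
By Corollary \ref{cor:sign}, $\sigma\cong\sigma_\pi$.
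Conversely, since $\chi(\sigma_\pi)>0$, the representation $\sigma_\pi$ occurs in $D_\bz(\kappa_k^+)$ for the pair attached to it, with multiplicity one.
This proves (1).

It also shows that the finitely generated representation $\cInd_{K_\bz}^HD_\bz(\kappa_k^+)$ has $\sigma_\pi$ as its only irreducible quotient, with multiplicity one.
As $\sigma_\pi$ is supercuspidal and $H$ is semisimple, $\sigma_\pi$ is projective and splits off.
The complement is finitely generated and has no irreducible quotient, so it is zero.
This proves (2).

If the pair has height $h$, the condition in (3) holds by Lemma \ref{lem:degree} (2).
Conversely, assume the condition, and let $\sigma$ occur in $D_\bz(\kappa_k^+)$.
By Proposition \ref{prop:first} (2), the pair has height $h(\sigma)$, and $\chi(\sigma)>0$.
Thus $\sigma\cong\sigma_\pi$, and the height is $h$.
\end{proof}

\begin{rem}
Every irreducible representation of $H$ with supercuspidal lifting is obtained in this way.
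The $\mcP_k$-orbits of flags are open, hence countable, and each is a finite union of $\mcJ_k$-orbits.
For a given orbit, the nonvanishing of $D_\bz(\kappa_k^+)$ and the condition in (3) are decided in finite groups.
Testing the orbits one after another therefore produces the inducing datum of $\sigma_\pi$ in finitely many steps.
\end{rem}

\subsection{The case of simple supercuspidal representations}
We illustrate the construction, for any $p$, with the representation $\pi_{1,\zeta}$ of \cite{Oi}, where $\zeta=\pm1$.
It is of symplectic type by \cite{Oi,AHKO}.
Let $\psi$ have level one, and let $\varpi_F$ be a uniformizer of $F$.
Define $e_i$ for all $i\in\Z$ by $e_{i-2n}=\varpi_Fe_i$, and define $\varpi$ by $\varpi e_{i+1}=e_i$.
Then $\mfA$ is the Iwahori order, $\mfH^1=\mfP$, $\mfJ=\mcO+\mfP$ and $\theta(1+x)=\psi(\tr\varpi^{-1}x)$.
The character $\Lambda$ is trivial on $F^\times$, and $\Lambda(\varpi)=\zeta$.

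We take for $B_1$ the symmetric form with $B_1(e_i,e_{2n-i})=(-1)^{n-i}$ and $B_1(e_i,e_j)=0$ for $2n\nmid i+j$.
Then $\varpi$ is skew for $B_1$, and $B_0=B_1\varpi^{-1}$ is alternating.
The coset $B_1J$ contains no alternating form, as one sees by evaluating at $(e_n,e_n)$.
The family of all alternating maps satisfies (F3).
Indeed, modulo $\mfP^2$ each product $AC$ in (F3) is self-adjoint for a form $B_k$ with $k$ even, whereas $\varpi^{-1}$ is skew.
We take this family as $\Gamma$.
Then $\alpha_1=0$, and $\alpha_0$ is a positive multiple of $\hat\Lambda(w_0)$.
So $\hat\Lambda(w_0)=1$ and $\hat\Lambda(w_1)=\zeta$.
We have $\mcJ_1=\mcJ_{3/2}$ and $\mcP_1=\mcJ_1\lan w_1\ran$, and $\kappa_1^+$ is the character which extends $\lambda_1$ and sends $w_1$ to $\zeta$.

We claim that the pair of least height is $(1,\bz)$ with
\[
z_i=(e_i,B_1e_i)\qquad(1\leq i\leq n).
\]
Let $\mathrm{gr}_i$ be the graded piece of $\bbV$ for $\val_1$ with basis $(e_i,0)$, $(0,B_1e_i)$.
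The group $\mcP_1$ acts on each $\mathrm{gr}_i$ by monomial matrices, with a kernel $\mcP_1^+$ which does not depend on $i$.
In particular no translate of $\bz$ under $\mcP_1$ is inward.
An element $r\in\mcP_1^+$ defines maps $r-1\colon\mathrm{gr}_{i+1}\to\mathrm{gr}_i$, with $2\times2$ matrices $Y_i$.
Since $r$ is an isometry, $(Y_i)_{11}=(Y_{2n-1-i})_{22}$.
Therefore
\[
\lambda_1(r)=\psi\Bigl(\sum_{i=0}^{2n-1}(Y_i)_{11}\Bigr)=\psi\Bigl(\sum_{i=0}^{n-1}\tr Y_i\Bigr).
\]

Now let $r\in N_\bz\cap\mcP_1$.
The basis vectors of $\mathrm{gr}_0,\ldots,\mathrm{gr}_n$ lie in $Z_{n-1}^\perp$, which $r-1$ maps into $Z_{n-1}$.
The image of $Z_{n-1}$ in $\mathrm{gr}_0$ is zero, so $r\in\mcP_1^+$ and $Y_0=0$.
For $1\leq i<n$, the image of $Y_i$ lies in the line of $z_i$, so $\tr Y_i$ is the reduction of the coefficient $c_i$ in the definition of $\psi_\bz$.
Thus $\lambda_1(r)=\psi_\bz(r)$, and $D_\bz(\kappa_1^+)\neq0$.
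The claim follows from Theorem \ref{thm:main} (3).

Hence $\sigma_\pi$ is compactly induced from the character $\kappa_1^+\psi_\bz^{-1}$ of $K_\bz$.
The element $w_1$ fixes every $z_i$.
Its image in $H$ is the negative of a reflection, and the character takes the value $\zeta$ on it.
This agrees with the equality of signs in the main theorem of \cite{Oi}.

\appendix
\section{Swan conductors of tensor products}\label{sec:Swan}
The following inequality is known (compare \cite{Hei}).
We include the proof in order to record the case of equality.

\begin{lem}\label{lem:Swan}
Let $\phi$ be an irreducible self-dual representation of the Weil group, and let $\phi'$ be a Weil--Deligne representation of the same dimension.
Then $\Sw(\phi'\otimes\phi)\geq\Sw(\phi\otimes\phi)$, with equality if and only if $\phi'$ and $\phi$ are isomorphic on wild inertia.
\end{lem}

\begin{proof}
Let $I^u$ be the ramification subgroups in the upper numbering.
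The difference of the two conductors is
\[
\int_0^\infty\bigl(\dim\Hom_{I^u}(\phi,\phi)-\dim\Hom_{I^u}(\phi,\phi')\bigr)\,du.
\]
By Clifford's theorem, $\phi|_{I^u}=m(\rho_1\oplus\cdots\oplus\rho_a)$, where the $\rho_i$ form one orbit under the Weil group.
They all occur in $\phi'$ with the same multiplicity $m'$, and $m'\leq m$ by dimension.
The integrand is $am(m-m')$.
It is nonnegative, and it vanishes exactly when $\phi'|_{I^u}\cong\phi|_{I^u}$.
For all small $u>0$, the group $I^u$ has the same image as wild inertia under $\phi\oplus\phi'$.
The assertion follows.
\end{proof}

\end{document}
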